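\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Del}{\mathrm{Del}_\delta}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\xw}{x^{\mathrm{worst}}}
\newcommand{\poly}{\mathrm{poly}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Trace reconstruction at every perturbation rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{trace} of a binary string is formed by deleting each bit independently with probability $\delta$. In \emph{smoothed trace reconstruction}, each bit of an arbitrary $n$-bit string is first resampled with probability $\sigma$, and the result must be recovered from its traces. For constant $\delta$, the best known bounds on traces and time are $n^{O(1/\sigma)}$ and the worst-case bound $\exp((\log n)^{3+o(1)})$.

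Let $L=\min\{n,(\log n)/\sigma\}$. For every constant $\delta<1$ and every $0\le\sigma\le1$, we give an algorithm that uses $\exp((\log L)^{2+o(1)})$ traces and runs in $n$ times that much time. For constant $\sigma$ this is $\exp((\log\log n)^{2+o(1)})$ traces and $n^{1+o(1)}$ time. For $\sigma=0$ it lowers the worst-case exponent from $3$ to $2$. We also prove that the smoothed sample complexity equals the worst-case sample complexity at length $L$, up to polynomial changes in the length and in the number of traces. In particular it is at least $L^{\Omega(\log\log L)}$.

The algorithm aligns the traces coarsely and then recovers one bit at a time by a recursion over length scales. The main new step is a linear filter that cancels the known part of the string at almost no cost.
\end{abstract}

\section{Introduction}

The deletion channel erases each bit of a string $x\in\{0,1\}^n$ independently with probability $\delta$, and does not reveal which positions were erased. Its output is called a \emph{trace}, and we write $\Del(x)$ for its distribution. \emph{Trace reconstruction} \cite{BKKM} asks how many independent traces, and how much time, are needed to recover $x$. We write $p=1-\delta$ throughout.

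\subsection{Prior work: Worst-case, average-case and smoothed reconstruction}

Let $\delta$ be constant. For worst-case strings, the number of traces was reduced from $\exp(\tilde O(n^{1/2}))$ \cite{HMPW} to $\exp(O(n^{1/3}))$ \cite{DOS,NP} and then to $\exp(\tilde O(n^{1/5}))$ \cite{Chase}. In 2026, Burudgunte, Valiant and Wang \cite{BVW} proved a quasipolynomial bound. Two preprints of OpenAI improved it to $\exp(O(\log^3n\,(\log\log n)^6))$ traces \cite{OAIa} and obtained the same bound on the running time \cite{OAIb}. A third \cite{OAIc} shows that $n^{\Omega(\log\log n)}$ traces are necessary, for every fixed $\delta\in(0,1)$ and every fixed positive success probability.

For uniformly random strings, subpolynomially many traces suffice \cite{PZ,HPPZ}. The best stated bound we know of is Rubinstein's $\exp(\tilde O(\log^{1/5}n))$ \cite{Rub}.

Chen, De, Lee, Servedio and Sinha \cite{CDLSS} introduced the smoothed model. An adversary picks $\xw\in\{0,1\}^n$, and the \emph{$\sigma$-perturbation} $\bx$ replaces each bit by a uniform bit independently with probability $\sigma$. The algorithm sees only traces of $\bx$. Their main theorem recovers $\bx$, with probability $1-\eta$ over the perturbation, using $(n/\eta)^{O(\frac1{\sigma p}\log\frac2p)}$ traces and time. They asked whether $n^{\Omega(1)}$ traces are necessary, and whether the dependence on $\sigma$ can be improved.

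\subsection{This work: One bound for all perturbation rates}

\begin{theorem}[Main theorem]\label{thm:main}
Fix $\gamma>0$. Let $n\ge3$, $0<\delta,\eta,\tau<1$ and $0\le\sigma\le1$, and put
\[
L=\min\Big\{n,\frac{\log(n/\eta)}{\sigma}\Big\}.
\]
There is an algorithm such that for every $\xw$, with probability at least $1-\eta$ over the $\sigma$-perturbation $\bx$, the algorithm recovers $\bx$ from its traces with probability at least $1-\tau$. The number of traces it uses is
\[
\exp\Big(O_\gamma\Big(\frac1p\log\frac2p\cdot\log^{2+\gamma}\frac{2L}{p}\Big)\Big)\cdot\log\frac2\tau,
\]
and its running time is $n$ times a bound of the same form.
\end{theorem}

For constant $\delta,\eta,\tau$ this has three consequences.
\begin{itemize}
\item If $\sigma\ge1/\poly(\log n)$, then $\exp((\log\log n)^{2+o(1)})$ traces and $n^{1+o(1)}$ time suffice. This answers both questions of \cite{CDLSS} mentioned above, and it includes the average case $\sigma=1$.
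\item The time is $n^{1+o(1)}$ whenever $\sigma\ge\exp(-(\log n)^{0.49})$. Polynomial time was previously known only for constant $\sigma$.
\item At $\sigma=0$, every string can be recovered with $\exp((\log n)^{2+o(1)})$ traces and time. This improves \cite{OAIa,OAIb}.
\end{itemize}

Our second result shows that $L$ is the right parameter. Let $W(n,\sigma)$ be the least number of traces with which a computationally unbounded algorithm achieves the guarantee above for $\eta=\tau=1/10$. Thus $W(n):=W(n,0)$ is the worst-case sample complexity.

\begin{theorem}[Equivalence with the worst case]\label{thm:equiv}
Fix $0<\delta<1$. There are $c,C>0$ such that for all large $n$ and all $0\le\sigma\le1$,
\[
W(\lfloor L^{1/3}\rfloor)^{c}\le W(n,\sigma)\le W(\lfloor L^{C}\rfloor)^{C}.
\]
\end{theorem}

Combining the two theorems with the lower bound of \cite{OAIc} gives the following.

\begin{corollary}\label{cor}
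For fixed $\delta$, we have $L^{\Omega(\log\log L)}\le W(n,\sigma)\le\exp((\log L)^{2+o(1)})$.
\end{corollary}

\subsection{Techniques}

\noindent\textbf{Worst-case algorithms.} The strategy of \cite{BVW} starts with a statistic that detects the first unknown bit from nearby. It repeatedly forms products of Fourier transforms of that statistic, and each round roughly squares the distance from which the bit is detected. There are about $\log_2\log n$ rounds. If a round replaces an accuracy $\eps$ by $\eps^{c}$, the final bound is about $\exp((\log n)^{\log_2c})$. The papers \cite{OAIa,OAIb} reach $c=8$. They use products of up to four factors, a chain of frequency pairs with prescribed differences, the Poisson inequality, and expansions into exponentially weighted gap statistics. We use this strategy and all four of these tools. The chain is a form of the frequency marching used for bispectrum inversion \cite{BBMZS}.

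\medskip
\noindent\textbf{Average-case algorithms.} The plan of aligning traces and then solving a short shifted instance comes from \cite{PZ,HPPZ,Rub}. Their alignment tests are analyzed for random strings, so we need a new test for perturbations of an unknown adversarial string.

\subsection{Our approach: Alignment and the next-bit problem}

Theorem~\ref{thm:main} has two ingredients. Only the first uses the perturbation.

\begin{lemma}[Alignment]\label{lem:align}
Let $\sigma>0$ and let $h\ge C\log(n/\eta)/(\sigma p)$ be an integer, where $C$ is a large absolute constant. Let $\ell=40h^{40}$ and $1\le B\le\ell^3$. Extend $\bx$ by $\ell^4$ uniform bits on each side. With probability at least $1-\eta/100$, the extended string has the following property for every $0\le i<n$.

A deterministic procedure {\tt Align}, which knows only the bits before position $i$, reads a trace from the left and stops. Let $S$ be the position just after the source of the last bit read. Then $S\in[i-B-\ell:i-B]$ except with probability $e^{-h^2}$. The stopping points for all $i$ are found in one pass, in time $n\cdot\poly(\ell)$.
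\end{lemma}

\begin{theorem}[Recovering the next bit]\label{thm:next}
Fix $\gamma>0$ and let $\ell$ be large in terms of $\gamma$. There are $B\in[\ell:\ell^2]$, a number $U=\exp(O_\gamma(\frac1p\log\frac2p\cdot\log^{2+\gamma}\ell))$ and an algorithm {\tt Next-bit} with the following property. Let $x\in\{0,1\}^{\Z}$ and let $\mu$ be a distribution on $[-B-\ell:-B]$. The algorithm is given $\mu$, the bits $x[-B-\ell:-1]$, and $U$ independent traces of $x[S:\infty)$, each with its own hidden $S\sim\mu$. It outputs $x_0$ with probability at least $0.9$, in time $U^{O(1)}$.
\end{theorem}

The proof of Theorem~\ref{thm:next} achieves $c=4+O(\gamma)$. Two new lemmas make this possible. Earlier arguments cut off the known past with a smooth window, which costs a constant factor in $\log(1/\eps)$ in every round. Lemma~\ref{lem:silence} instead finds a filter that cancels a long stretch of the past, and costs only a factor $1+O(\gamma)$. Lemma~\ref{lem:phase} then recovers a Fourier transform to accuracy $\eps$, in geometric mean, from fourfold products known to accuracy $\eps^4$. It needs no lower bound on the transform.

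\subsection{Discussion and future work}

We do not close the gap in Corollary~\ref{cor}. The natural target is $L^{\Theta(\log\log L)}$, and we can neither prove nor refute it. By Theorem~\ref{thm:equiv}, this question is equivalent to its special case $\sigma=0$. Reaching the target by our method would require $c=2$ in place of $c=4$. We have also not optimized for $\delta\to0$, where \cite{OAIa,OAIb} give better worst-case bounds.

\section{Preliminaries}

\noindent\textbf{Notation.} We write $[a:b]=\{a,\dots,b\}$ and $x[a:b]=(x_a,\dots,x_b)$. Logarithms are natural. The parameters $n,\delta,\sigma$ are known to the algorithm. Finite strings are followed by infinitely many zeros. We may attach any known string to either end of $x$, since we can simulate its trace. Running time counts arithmetic operations, and we do not track rounding errors.

\medskip
\noindent\textbf{Signals and filters.} A \emph{signal} is a function $g:\Z\to[-1,1]$. We write $g_T$ for the sequence $u\mapsto g(T+u)$ on $u\ge0$. For a bounded sequence $v$ on $u\ge0$, let $\widehat v(w)=\sum_{u\ge0}v(u)e^{-wu}$. A \emph{filter} is a summable sequence $\phi$ on $u\ge0$, acting by $(\phi*g)(u)=\sum_{d\ge0}\phi(d)g(u-d)$.

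\medskip
\noindent\textbf{Constants.} We may assume that $\gamma$ is small, and it suffices to prove the theorems with $O(\gamma)$ in place of $\gamma$. Constants hidden in $O(\gamma)$ are absolute.

\section{Aligning traces: Proof of Lemma~\ref{lem:align}}

Put $K=h^8$, $\lambda=h^{32}$, $D=4K\lambda=\ell/10$ and $m=\lceil pD\rceil$. Note that $\sigma,p\ge1/h$, and that the extended string $x$ has length $n'\le e^{h}$. Let $P_a$ be the law of the first $m$ bits of a trace of $x[a:a+2D-1]$.

\begin{claim}\label{clm:sep}
With probability at least $1-\eta/100$, every two disjoint windows of the extended string satisfy $\sum_Y\min\{P_a(Y),P_{a'}(Y)\}\le e^{-h^3}$.
\end{claim}

\begin{proof}
Let $z,z'$ be the two windows, indexed from $1$. All their bits are independent, with variance at least $\sigma/4$. Split $[0,3K\lambda]$ into $K$ blocks of length $3\lambda$. On each third of a block consider the bump $\sin^2(\pi u/\lambda)$. Let $\psi_j$ be a combination of the three bumps in block $j$, with a unit coefficient vector, such that
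\[
\sum_i\psi_j'(i)\,\E z_i=\sum_i\psi_j'(i)\,\E z'_i=0 .
\]
This is possible because there are only two constraints. We have $|\psi_j|\le1$, $|\psi_j'|\le\pi/\lambda$ and $\sum_i\psi_j(i)^2=3\lambda/8$, and $\psi_j'$ is $O(\lambda^{-2})$-Lipschitz.

Let $G_j=\sum_i\psi_j(i)(z_i-z_i')$. These sums are independent. By the Berry--Esseen theorem, each satisfies $|G_j|\ge0.1\sqrt{\sigma\lambda}$ with probability at least $1/2$. So by Hoeffding's inequality, except with probability $e^{-\Omega(h^4)}$:
\begin{itemize}
\item[(a)] at least $K/4$ indices $j$ have $|G_j|\ge0.1\sqrt{\sigma\lambda}$;
\item[(b)] for every $j$, both $|\sum_i\psi_j'(i)z_i|$ and $|\sum_i\psi_j'(i)z'_i|$ are at most $h^2/\sqrt\lambda$.
\end{itemize}
Take a union bound over pairs of windows, and fix $z,z'$ satisfying (a) and (b). Let $\Psi=\sum_j\operatorname{sign}(G_j)\psi_j$ and $Z(Y)=\sum_{j=1}^m\Psi(j/p)Y_j$. By (a),
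\begin{equation}\label{eq:gap}
p\sum_i\Psi(i)z_i-p\sum_i\Psi(i)z_i'\ge h^{22.5}/40 .
\end{equation}
We show that for a trace $Y$ of $z$, we have $Z(Y)=p\sum_i\Psi(i)z_i+O(h^{22})$ except with probability $e^{-\Omega(h^4)}$. The same holds for $z'$, so \eqref{eq:gap} then proves the claim.

Let $r_i$ indicate that bit $i$ survives, and let $X_i=\sum_{j\le i}(r_j-p)/p$. Except with probability $e^{-\Omega(h^4)}$, all $|X_i|\le h^3\sqrt D$. In that case Taylor's theorem gives
\[
Z(Y)=\sum_{i\le D}r_iz_i\Psi(i+X_i)=\sum_ir_iz_i\Psi(i)+\sum_ir_iz_iX_{i-1}\Psi'(i)+O(h^{22}).
\]
The first sum on the right is $p\sum_iz_i\Psi(i)+O(h^2\sqrt D)$ by Hoeffding's inequality. The second equals
\[
\sum_i(r_i-p)z_iX_{i-1}\Psi'(i)+\sum_j(r_j-p)c_j,\qquad c_j=\sum_{i>j}z_i\Psi'(i).
\]
The first term here is a martingale. Stopping it when $|X_i|$ exceeds $h^3\sqrt D$, Azuma's inequality bounds it by $O(h^5D/\lambda)$. By (b), $|c_j|\le3\pi+Kh^2/\sqrt\lambda=O(1)$, so the second term is $O(h^2\sqrt D)$. Each of these bounds is $O(h^{22})$ and fails with probability $e^{-\Omega(h^4)}$.
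\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:align}]
{\tt Align} cuts the trace into chunks of $m$ bits. Let $S_r$ be the position just after the source of the last bit of chunk $r-1$. Both $S_1$ and $\tilde S_0$ are the left end of the string. On reading chunk $r$, the procedure lets $\tilde S_r$ be the position $a\in[\tilde S_{r-1}-2D:\tilde S_{r-1}+4D]$ of the string that maximizes $P_a(\text{chunk})$. This takes $\poly(\ell)$ time by dynamic programming. It stops once $\tilde S_r\ge i-B-8D$, or after $n'$ chunks. It uses no bit of $x$ at position $i$ or later.

Suppose $|\tilde S_{r-1}-S_{r-1}|<2D$ and $S_r\le S_{r-1}+2D$. Then $S_r$ is among the candidates. Except with probability $e^{-\Omega(pD)}$, chunk $r$ comes from the $2D$ bits starting at $S_r$, and can be coupled to a draw from $P_{S_r}$. By Claim~\ref{clm:sep}, a fixed candidate at distance at least $2D$ is as likely as $S_r$ with probability at most $e^{-h^3}$. A union bound shows that both inequalities hold for all chunks, except with probability $e^{-h^2}$. At the stop we have $\tilde S_r\in[i-B-8D:i-B-4D]$, so $S_{r+1}\in[i-B-10D:i-B]$.
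\end{proof}

{\tt Align} stops without looking ahead. Hence, given $S$, the unread part of the trace is a trace of $x[S:\infty)$. The probability of each value $S\le i$ depends only on the bits before position $i$.

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:next}]
We recover the bits from left to right. For each bit we take the majority of $O(\log n)$ runs of {\tt Next-bit}, and we reuse the same traces for all bits.

If $L=n$, take $\ell=n+O_\gamma(1)$. To recover bit $i$, prepend $B-i$ zeros, so that $S=-B$ always.

Otherwise take $h=\lceil C\log(n/\eta)/(\sigma p)\rceil$, with $C=C(\gamma)$ so large that $e^{-h^2}\le1/(1000U)$. This is possible because $\log U=O_\gamma(h\log^4h)$. Use {\tt Align} to produce the shifted traces. To estimate $\mu$ within total variation distance $1/(100U)$, also run {\tt Align} on $O(\ell U^2\log n)$ simulated traces of the recovered prefix, whose source positions we record. These simulated traces are extended as the prefix grows. The $U$ inputs of one run are then within total variation distance $0.1$ of ideal inputs, so each run is correct with probability at least $0.8$.

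By Markov's inequality, with probability at least $1-\eta$ over $\bx$, the padding satisfies Lemma~\ref{lem:align} with probability at least $0.99$. For such $\bx$ the whole algorithm succeeds with probability at least $0.9$. Repeat it $O(\log(2/\tau))$ times and output the most frequent string. The stated bounds follow because $\log\ell=O_\gamma(\log(2L/p))$ and $\log n\le L$.
\end{proof}

\section{Recovering the next bit: Proof of Theorem~\ref{thm:next}}

\subsection{Queries and the change of scale}

Let $C_1=C_1(\gamma)\ge2$ be the constant fixed in Section~\ref{sec:step}.

\begin{definition}
A \emph{query of scale $R$ and precision $E$} is a triple $(g,T,s)$, consisting of a signal, an integer and a complex number, such that
\[
0\le T\le30ER,\qquad |g(u)|\le e^{-4E}\ \ (0\le u<T),\qquad \frac1R\le\Re s\le\frac{C_1}R,\qquad|\Im s|\le\gamma\Re s.
\]
An \emph{answer} is a number within $e^{-E}$ of $\widehat{g_T}(s)$.
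\end{definition}

The following theorem does not involve traces. We prove it in Section~\ref{sec:step}.

\begin{theorem}[Changing scale]\label{thm:step}
There is $C=C(\gamma)\ge C_1/\gamma$ such that the following holds. Let $R\ge C$, $R'\ge CR$, $E\ge C\log R'$ and $N=\lceil32ER'\rceil$. Let $(g,T,s)$ be a query of scale $R$ and precision $E$, and suppose that $g(u)$ is known for $u<0$. Then the query can be answered in time $e^{O(E)}$ from answers to $e^{O(E)}$ queries $(b,T',s')$ of scale $R'$ and precision $E'=(4+O(\gamma))E\ge4E$.

Each $b(u)$ is an explicit linear combination of $N^{O(1)}$ products, with coefficients of total modulus $O(1)$. Each product has between two and four factors, each of the form
\[
\sum_{d\ge0}e^{-(1/N+\ii\omega)d}g(u-d),\qquad|\omega|\le C/R.
\]
\end{theorem}

\subsection{The recursion}

In this section, constants other than those in $O(\gamma)$ may depend on $\gamma$. Put $\Lambda=\log\ell$, $A=\Lambda^\gamma$, $R_0=C$ and $E_0=2C\log\Lambda$. Let $E_{j+1}=E_j'$ as in Theorem~\ref{thm:step}, and let
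\[
R_{j+1}=\begin{cases}R_jA^{1/2}&\text{if }R_j<\Lambda^{20},\\ R_j^2/\Lambda^{10}&\text{otherwise,}\end{cases}\qquad N_j=\lceil32E_jR_{j+1}\rceil.
\]
Let $J$ be least with $R_J\ge C\ell$, and set $B=\lceil\Lambda^7R_J\rceil\in[\ell:\ell^2]$. There are $O(1)$ steps of the first kind. Each later step doubles $\log(R_j/\Lambda^{10})$. Hence
\[
J\le\log_2\Lambda+O(1),\qquad E_J\le\Lambda^{2+O(\gamma)},\qquad\log R_j\le2^j\log\Lambda,
\]
and Theorem~\ref{thm:step} applies at every step.

At level $0$ the signal is $x$ itself, with $T=0$. The sequences $v$ with entries in $\{0,\pm1\}$ and $v(0)\ne0$ form a compact set, and no $\widehat v$ vanishes identically on $[1/R_0,2/R_0]$. So there are $c>0$ and finitely many points $s$ in this interval such that $\max_s|\widehat v(s)|\ge c$ for all these $v$. For large $\ell$ we have $e^{-E_0}<c/10$. Answers at these points therefore determine $x_0$, by enumerating a constant number of bits.

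Applying Theorem~\ref{thm:step} $J$ times reduces the problem to $e^{O(E_J)}$ queries of scale $R_J$ and precision $E_J$. We may assume that $x_u=0$ for $u<-B-\ell$. The value at time $u$ of each signal in the recursion depends only on bits at positions at most $u$. So all values at negative times can be computed.

\subsection{Answering the last queries from traces}

We first record a way to continue an estimate analytically.

\begin{lemma}\label{lem:cont}
Let $Z=2/p$, $A_1\ge1$, $\mathcal B\ge2$ and $0<\eps<1$. Let $F$ be analytic with $|F|\le\mathcal B$ on the disc $|\zeta-Z|\le Z+1/A_1$. Suppose that for each $\zeta$ with $|\zeta-Z|=Z/2$, one trace gives an unbiased estimator of $F(\zeta)$ bounded by $\mathcal B$. Then one trace gives an estimator of $F(0)$ with bias at most $\eps$, bounded by $(A_1\mathcal B/(p\eps))^{O(A_1/p)}$.
\end{lemma}

\begin{proof}
Write $F=\sum_jf_j(\zeta-Z)^j$, so that $|f_j|\le\mathcal B(Z+1/A_1)^{-j}$. At $\zeta=0$, the terms of degree greater than $d=O(A_1Z\log(A_1Z\mathcal B/\eps))$ contribute at most $\eps$. Choose $\zeta$ uniformly on the smaller circle, and multiply the estimator by $\sum_{j\le d}(-Z/(\zeta-Z))^j$. This factor has modulus at most $2^{d+1}$. By Cauchy's formula the product has mean $\sum_{j\le d}f_j(-Z)^j$.
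\end{proof}

Fix a query $(g,T,s)$ of level $J$. Put $E=E_J$ and $\Omega=\Re s/\gamma\le1/\ell$. Let $w=1/B+\ii\theta$ with $|\theta|\le\Omega$. Let $g^S$ be the signal computed by the same formula as $g$ after setting $x_u=0$ for $u<S$.

\medskip
\noindent\textbf{Trees.} Expanding the recursion writes $g(u)$ as a linear combination of sums
\[
\sum\ \prod_{v\ne\mathrm{root}}e^{-s_v(u_{\mathrm{parent}(v)}-u_v)}\prod_{\text{leaves }v}x_{u_v}.
\]
Each sum belongs to a tree of depth $J$ in which every node has at most four children. It ranges over times $u_v\le u_{\mathrm{parent}(v)}$ with $u_{\mathrm{root}}=u$. A node at height $j<J$ has $s_v=1/N_v+\ii\omega_v$, where $N_v=N_j$ and $|\omega_v|\le C/R_j$. Give the root $s_v=w$ and $N_v=B$.

A tree has at most $k=2\cdot4^J=O(\Lambda^2)$ nodes, and $\sum_j4^{J-j}\log N_j=O(\Lambda^2\log\Lambda)$. Consequently the number of trees, the total modulus of their coefficients, the product $\prod_v4N_v$, and the number of weak orderings of the nodes of a tree are all $\exp(O(\Lambda^2\log\Lambda))$. Our choice of scales ensures that every node satisfies
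\begin{equation}\label{eq:node}
|\Im s_v|\le A\Re s_v\qquad\text{or}\qquad k(\Im s_v)^2\le\Re s_v .
\end{equation}
The first inequality holds at steps of the first kind, where $E_j=O(\log\Lambda)$. The second holds at later steps and at the root.

\begin{claim}\label{clm:est}
The number $\E_{S\sim\mu}\sum_{u\ge S}g^S(u)e^{-w(u-S)}$ can be estimated within $e^{-3E}$, with failure probability $\beta$, using $\exp(\frac1p\log\frac2p\cdot\Lambda^{2+O(\gamma)})\log(2/\beta)$ traces and time.
\end{claim}

\begin{proof}
Fix a tree and a weak ordering of the times of its nodes. Let $t_1<\dots<t_r$ be the distinct times. Let $d_1=t_1-S$, and $d_l=t_l-t_{l-1}-1$ for $l\ge2$. Up to a known factor of modulus at most $1$, the contribution of this ordering is
\[
\Phi_x(z)=\E_S\sum_{d_1,\dots,d_r\ge0}\ \prod_lz_l^{d_l}\prod_{l\in\mathcal M}x_{t_l}.
\]
Here $\mathcal M$ lists the times occupied by leaves, and $z_l=e^{-a_l-\ii\theta_l}$, where $a_l+\ii\theta_l$ is $w$ plus the sum of the $s_v$ over the tree edges spanning gap $l$. Let $\Phi_Y$ be the same sum for a trace $Y$, counted from its first bit. Each selected bit survives with probability $p$, and each bit in gap $l$ contributes a factor with mean $\delta+py_l$. Hence
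\begin{equation}\label{eq:gen}
\E\,\Phi_Y(y_1,\dots,y_r)=p^r\,\Phi_x(\delta+py_1,\dots,\delta+py_r)\qquad(|y_l|<1).
\end{equation}
This is the generalized deletion polynomial identity of \cite{CDLSS}.

Put $\chi(z)=1/(1-z)$. Then $\chi(y)=p\chi(\delta+py)$. Also $|z|<1$ exactly when $\Re\chi(z)>1/2$, and in that case
\begin{equation}\label{eq:chi}
2\Re\chi(z)-1=\frac{1-|z|^2}{|1-z|^2},\qquad\frac1{1-|z|}\le\frac{2|\chi(z)|^2}{2\Re\chi(z)-1}.
\end{equation}
By \eqref{eq:node} and Cauchy--Schwarz, $|\theta_l|\le Aa_l+\sqrt{a_l}$. With $a=\min\{a_l,1\}$, this gives $|1-z_l|^2\le a+\min\{\theta_l^2,4\}\le6Aa$, while $1-|z_l|^2\ge a/2$. So $\Re\chi(z_l)\ge1/2+1/(24A)$.

For $l\ge2$, consider a node at time $t_{l-1}$ that is closest to the root. Its parent edge spans gap $l$. Assign this node to gap $l$, and assign the root to gap $1$. Distinct gaps receive distinct nodes $v$, and $|\chi(z_l)|\le2N_v$.

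Now define $z_l(\zeta)$ by $\chi(z_l(\zeta))=\chi(z_l)+\zeta$, and let $F(\zeta)=\Phi_x(z(\zeta))$. Take $A_1=48A$. On the large disc of Lemma~\ref{lem:cont}, \eqref{eq:chi} gives
\[
|F|\le\prod_l\frac1{1-|z_l(\zeta)|}\le\exp\big(O(\Lambda^2\log(\Lambda/p))\big).
\]
On the small circle we have $\Re\zeta\ge1/p$, so the points $y_l$ with $\chi(y_l)=p\chi(z_l(\zeta))$ satisfy $\Re\chi(y_l)\ge1$. Then \eqref{eq:gen} gives an unbiased estimator with a bound of the same form. It is computed by dynamic programming, and by geometric decay it may be truncated at negligible cost. Apply Lemma~\ref{lem:cont} and Hoeffding's inequality, and sum over trees and orderings.
\end{proof}

For $u\ge0$, every term of $g(u)-g^S(u)$ has a root-to-leaf path of total length at least $B$. Using half of the decay on each edge, and $B\ge\Lambda^4N_{J-1}$, we get
\[
|g(u)-g^S(u)|\le e^{O(\Lambda^2\log\Lambda)}e^{-B/(2N_{J-1})}\le e^{-4E}.
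\]
The terms with $u<0$ in Claim~\ref{clm:est} are known. Subtracting them leaves
\[
\E_S[e^{wS}]\,e^{-wT}\,\widehat{g_T}(w)+O(Be^{-4E}).
\]
The known multiplier has modulus $\Omega(1)$, because $|S|\le2B$, $T\le B$ and $|\theta|\ell\le1$. So we learn $\widehat{g_T}(1/B+\ii\theta)$ within $e^{-2E}$ for all $|\theta|\le\Omega$, using a grid of $e^{O(E)}$ values of $\theta$. Lemma~\ref{lem:line} below, with the identity filter and $\lambda=1/B$, now answers the query. We use fresh traces for each of the $e^{O(E)}$ estimates and take a union bound. This proves Theorem~\ref{thm:next}.\qed

\section{Changing scale: Proof of Theorem~\ref{thm:step}}\label{sec:step}

\subsection{Three lemmas}

The first lemma cancels a stretch of the past that is much longer than its distance from the present.

\begin{lemma}[Silencing]\label{lem:silence}
For every integer $K\ge1$ and $0<\beta<1$ there is an integer $C_0$ with the following property. Let $t_0\ge1$ be an integer, $n_0=C_0t_0$, $E\ge C_0\log(2t_0)$ and $a_1,\dots,a_{n_0}\in[-1,1]$. One can efficiently find $t\in[t_0:n_0]$ and real numbers $Q_0=1,Q_1,\dots,Q_{r}$, with $Kt+r\le n_0$, such that
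\[
\sum_j|Q_j|\le e^{\beta E},\qquad\Big|\sum_jQ_ja_{i+j}\Big|\le e^{-79E}\quad\text{for all }i\in[t:Kt].
\]
\end{lemma}

\begin{lemma}[Phase retrieval]\label{lem:phase}
Let $1\le q\le P$ be integers and $0<\eps<1$. Let $Y_{-P},\dots,Y_P$ be complex numbers with $|Y_i|\le1$ and $Y_{-i}=\overline{Y_i}$. Suppose we know, within $\eps^4/100$, every product of two, three or four of them whose indices have sum in $[-q:q]$. Then we can efficiently compute numbers $\tilde Y_i$ and $\rho_i=\rho_{-i}\ge\eps^3$ such that
\[
|Y_i-\tilde Y_i|\le O(P/q)\rho_i,\qquad\prod_{i=0}^{I-1}\rho_i\le\eps^I\quad\text{for every }I\le P+1.
\]
\end{lemma}

For the third lemma and the rest of this section, put
\[
a=\Re s,\qquad\Omega=a/\gamma,\qquad\mathcal P(\theta)=\frac{a}{\pi(a^2+\theta^2)}.
\]
The interval $[-\Omega,\Omega]$ has $\mathcal P$-mass at least $1-\gamma$.

\begin{lemma}[From a line to a point]\label{lem:line}
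Let $|\Im s|\le\gamma a\le\gamma$ and $e^{-\gamma E}\le\lambda\le\gamma a$, with $E$ large in terms of $\gamma$. Let $\phi$ be a known filter of length at most $e^E$ with $\|\phi\|_1\le1$, and let $v$ be an unknown sequence in $[-1,1]$. Suppose we know step functions $\tilde V$ and $\rho\ge e^{-5E}$ on $[-\Omega,\Omega]$, with $e^{O(E)}$ steps, such that
\[
|(\widehat\phi\,\widehat v)(\lambda+\ii\theta)-\tilde V(\theta)|\le\rho(\theta),\qquad
\int_{-\Omega}^{\Omega}\log\frac{\rho(\theta)}{|\widehat\phi(\lambda+\ii\theta)|}\,\mathcal P(\theta)\,d\theta\le-(1+6\gamma)E.
\]
Then $\widehat v(s)$ can be computed within $e^{-E}$ in time $e^{O(E)}$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:step} assuming the lemmas}

Take $C_0$ from Lemma~\ref{lem:silence} with $K=\lceil31/\gamma\rceil$ and $\beta=\gamma^3$. Put $C_1=8C_0$, and let $C$ be sufficiently large. In particular $N\le e^{\gamma^3E}$.

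\medskip
\noindent\textbf{Step 1: Silencing the past.} Let $\Delta=\lfloor\gamma^2/a\rfloor$, so that $\gamma^2/(2a)\le\Delta\le R$, and let $m=\lceil30E\rceil$. Let $\kappa$ be the $m$-fold convolution of the uniform distribution on $[0:8\Delta-1]$. Apply Lemma~\ref{lem:silence} to the known numbers $a_i=(\kappa*g)(-i\Delta)$, with $t_0=\lfloor\gamma ER'/(C_0\Delta)\rfloor$. Let $Q$ be the filter with entry $Q_j/\sum_l|Q_l|$ at $j\Delta$. Define
\[
\phi=Q*\kappa,\qquad y=\phi*g,\qquad o=t\Delta,\qquad\lambda=\gamma E/o,\qquad D=\lceil30E/\lambda\rceil.
\]
Then $\|\phi\|_1\le1$, $1/R'\le\lambda\le2C_0/R'$, $\lambda\le\gamma a$, $T\le o$ and $D\le Ko$. We claim that
\begin{equation}\label{eq:silent}
|y(u)|\le e^{-30E}\qquad\text{for }-D\le u\le-o.
\end{equation}
At multiples of $\Delta$ in $[-Ko:-o]$ we have $|y|\le e^{-79E}$. Any other $u$ in the range lies in the span of $m$ consecutive such multiples $u_1,\dots,u_m$. The $m$-th finite differences of $y$ are at most $(4\Delta)^{-m}$, since each of the $m$ factors of $\kappa$ absorbs one difference. A divided difference on integer nodes is a convex combination of those on consecutive integers (see \cite{dB}). So polynomial interpolation at $u_1,\dots,u_m$ has error at most $\frac{(4\Delta)^{-m}}{m!}\prod_i|u-u_i|\le4^{-m}$ at $u$. The Lagrange basis polynomials have total modulus at most $4^m$ there. Thus $|y(u)|\le4^{-m}+4^me^{-79E}$, which proves \eqref{eq:silent}.

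The filter $\phi$ loses little on the band $|\theta|\le\Omega$. There $\Delta|\theta|\le\gamma$ and $\lambda\Delta\le\gamma^3$, so
\[
|\widehat\kappa(\lambda+\ii\theta)|\ge\big(e^{-8\lambda\Delta}\cos(4\Delta\theta)\big)^m\ge e^{-O(\gamma)E}.
\]
The function $-\log|\widehat Q(\lambda+\ii\theta)|$ is nonnegative and has period $2\pi/\Delta>2\Omega$. By Jensen's formula its mean is at most $-\log Q(0)\le\gamma^3E$. Since $\mathcal P\le1/(\pi a)$, its integral against $\mathcal P$ over the band is at most $2\gamma^3E/(a\Delta)\le4\gamma E$. Therefore
\begin{equation}\label{eq:loss}
\int_{-\Omega}^{\Omega}-\log|\widehat\phi(\lambda+\ii\theta)|\,\mathcal P(\theta)\,d\theta\le O(\gamma)E.
\end{equation}

\medskip
\noindent\textbf{Step 2: Products are queries.} Define
\[
Y_\theta(u)=\frac\lambda2\sum_{d=0}^{D-1}y(u+d)e^{-(\lambda+\ii\theta)d},\qquad\text{so that }|Y_\theta(u)|\le1.
\]
Take frequencies $\theta_1,\dots,\theta_r$ with $2\le r\le4$ and $|\sum_l\theta_l|\le\gamma\lambda$. Put
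\[
\Pi=\prod_lY_{\theta_l},\quad s'=r\lambda+\ii\sum_l\theta_l,\quad T'=D-o,\quad
b^*(u)=\tfrac14\big(\Pi(u-D)-e^{-s'}\Pi(u-D+1)\big).
\]
The sum defining $\widehat{b^*_{T'}}(s')$ telescopes, and so
\begin{equation}\label{eq:tele}
\widehat{b^*_{T'}}(s')=\tfrac14\,\Pi(-o).
\end{equation}
Moreover
\[
Y_\theta(u)-e^{-(\lambda+\ii\theta)}Y_\theta(u+1)=\tfrac\lambda2\big(y(u)-e^{-(\lambda+\ii\theta)D}y(u+D)\big).
\]
By \eqref{eq:silent}, this gives $|b^*(u)|\le e^{-30E}$ for $0\le u<T'$. The numbers $T'$ and $s'$ are in the ranges required at scale $R'$.

\medskip
\noindent\textbf{Step 3: Exponential filters.} Each factor in $b^*(u)$ has the form $(f*g)(u)$, where $f=\kappa*\psi$ is supported on $[0:N]$ and $\psi$ is a filter with $\|\psi\|_1\le1$. Expand $f(d)e^{d/N}$ in a discrete Fourier series of period $mN$. This gives a filter
\[
f^\circ(d)=\sum_\omega c_\omega e^{-(1/N+\ii\omega)d},\qquad c_\omega=\frac{\widehat f(-1/N-\ii\omega)}{mN},\qquad\omega\in\frac{2\pi}{mN}\Z\cap(-\pi,\pi],
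\]
with $\sum|c_\omega|\le e$ and $\|f^\circ-f\|_1\le2e^{-m}$. For $w=-1/N-\ii\omega$ with $2/\Delta\le|\omega|\le\pi$, we have $|\widehat\psi(w)|\le e$ and
\[
|\widehat\kappa(w)|=\left|\frac{1-e^{-8\Delta w}}{8\Delta(1-e^{-w})}\right|^m\le\Big(\frac{3\pi}{32}\Big)^m\le e^{-m}.
\]
Discarding these frequencies changes $f^\circ$ by $O(Ne^{-m})$ in $\ell_1$ norm. The remaining ones satisfy $|\omega|\le2/\Delta\le C/R$.

Make this replacement in every factor of $b^*$, and take real and imaginary parts. We obtain two signals $b$ of the form required by the theorem, within $e^{-28E}$ of $\Re b^*$ and $\Im b^*$. For any precision $E'\in[4E,5E]$, each $(b,T',s')$ is a valid query. By \eqref{eq:tele}, the two answers give $\Pi(-o)$ within $10e^{-E'}$.

\medskip
\noindent\textbf{Step 4: The answer.} Let $\eps=e^{-(1+c\gamma)E}$ and $E'=(4+5c\gamma)E$, where $c$ is a large absolute constant. Let $P=\lceil e^{6E}\rceil$, $\xi=\Omega/(P+1)$ and $q=\lfloor\gamma\lambda/\xi\rfloor$, so that $P/q\le e^{\gamma E}$. Steps 2 and 3 supply the data needed to apply Lemma~\ref{lem:phase} to $Y_i=Y_{i\xi}(-o)$.

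Split $g$ into its parts on $u<0$, on $0\le u<T$ and on $u\ge T$. With $w=\lambda+\ii\theta$ this gives
\[
Y_\theta(-o)=(\text{a known number})+\tfrac\lambda2e^{-w(o+T)}\,\widehat\phi(w)\,\widehat{g_T}(w)+O(e^{-4E}).
\]
We have $\lambda(o+T)\le2\gamma E$ and $\rho_i\ge e^{-4E}$. The function $\widehat\phi\,\widehat{g_T}$ is $O(\lambda^{-2})$-Lipschitz in $\theta$. So for $i\xi\le|\theta|\le(i+1)\xi$ we know it within $\rho(\theta)=e^{O(\gamma)E}\rho_i$.

The density $\mathcal P$ is even and decreasing in $|\theta|$, and every partial sum $\sum_{i<I}\log(\rho_i/\eps)$ is nonpositive. Summation by parts gives
\[
\int_{-\Omega}^{\Omega}\log\rho(\theta)\,\mathcal P(\theta)\,d\theta\le O(\gamma)E+(1-\gamma)\log\eps.
\]
Together with \eqref{eq:loss}, this verifies the hypothesis of Lemma~\ref{lem:line} once $c$ is large. That lemma answers the query.\qed

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:silence}]
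For a height $r$, let $v_j=e^{80E}(a_j,\dots,a_{j+r-1})^\top$, and define
\[
\mathcal D(r,t)=\log\det\Big(I_r+\sum_{j=t}^{n_0-r}v_jv_j^\top\Big).
\]
We use three facts. First, Hadamard's inequality gives $0\le\mathcal D(r,t)\le161Er$.

Second, $\mathcal D(2r,t)\le2\mathcal D(r,t)$. Indeed, Fischer's inequality bounds the determinant at height $2r$ by the product of the determinants of its two diagonal blocks. Each block is the matrix for $\mathcal D(r,t)$ with some of the terms $v_jv_j^\top$ omitted.

Third, let $V$ have columns $v_{t+1},\dots,v_{n_0-r}$. The matrix determinant lemma and the formula for regularized least squares give
\begin{equation}\label{eq:ls}
e^{\mathcal D(r,t)-\mathcal D(r,t+1)}=1+v_t^\top(I+VV^\top)^{-1}v_t=\min_{Q_0=1}\Big(\sum_jQ_j^2+\Big\|\sum_jQ_jv_{t+j}\Big\|_2^2\Big).
\end{equation}

Let $\nu=\lceil400K/\beta\rceil$ and $C_0=2^{\nu+3}K$. Put $t_k=2^kt_0$ and $r_k=2Kt_k$. Suppose that \eqref{eq:ls} exceeds $e^{\beta E}$ whenever $k<\nu$, $r=r_k$ and $t_k\le t<2t_k$. Then
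\[
\frac{\mathcal D(r_{k+1},t_{k+1})}{r_{k+1}}\le\frac{\mathcal D(r_k,2t_k)}{r_k}\le\frac{\mathcal D(r_k,t_k)}{r_k}-\frac{\beta E}{2K}.
\]
After $\nu$ steps this contradicts the first fact. So for some $k$ and $t$, the minimum in \eqref{eq:ls} is at most $e^{\beta E}$. The minimizer satisfies $\sum|Q_j|\le\sqrt{n_0}\,e^{\beta E/2}\le e^{\beta E}$. It also satisfies the second required bound for all $i\in[t:t+r_k-1]$, a range that contains $[t:Kt]$. We find it by solving each of these least-squares problems.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
Let $m_i=m_{-i}$ be the square root of the estimate of $|Y_i|^2$, after clipping that estimate to $[\eps^4,1]$. Then $|Y_i|^2\le2m_i^2$. If $m_i>\eps^2$, then also $|Y_i|^2\ge m_i^2/2$. For multiples $t$ of $q$ in $[0:P]$, and for $i\in[0:P]$, define
\[
M(t)=\max_jm_jm_{j+t},\qquad M_i=\max\Big\{\eps^2,\ \min_{t\le i}M(t)\Big\},\qquad\rho_i=\frac{\eps\,m_i}{\sqrt{M_i}}.
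\]
The sequence $M_i$ is nonincreasing, and $\rho_i\ge\eps^3$.

\emph{The estimates.} If $M_i=\eps^2$, set $\tilde Y_i=0$. The error is then at most $2m_i=2\rho_i$. Otherwise, for each multiple $t\le i$ of $q$, let $\alpha_t=Y_{j+t}\overline{Y_j}$, where $j$ attains $M(t)$. Both $m_j$ and $m_{j+t}$ exceed $\eps^2$, so $|\alpha_t|\ge M_i/2$.

Our data contain $|\alpha_t|^2$ and $\alpha_{t}\overline{\alpha_{t-q}}$ with relative error at most $\eps^4/(25M_i^2)$. Since $\alpha_0>0$, adding up arguments determines each $1/\overline{\alpha_t}$ with relative error $O(P/q)\eps^4/M_i^2$. For $t=q\lfloor i/q\rfloor$ the data also contain $Y_i\overline{\alpha_t}$. Multiplying these two estimates gives $Y_i$ with error
\[
O(P/q)\Big(\frac{m_i\eps^4}{M_i^2}+\frac{\eps^4}{M_i}\Big)\le O(P/q)\frac{m_i\eps^2}{M_i}\le O(P/q)\rho_i.
\]
Negative indices are obtained by conjugation.

\emph{The product bound.} It suffices to show that for any $I\le P+1$ consecutive indices,
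\[
\prod m_j\le\prod_{i=0}^{I-1}\sqrt{M_i}.
\]
We use induction on $I$, the case $I=0$ being trivial. Choose $t\le I-1$ with $M(t)\le M_{I-1}$. If $t=0$, then every $m_j\le\sqrt{M_{I-1}}$ and we are done.

Otherwise remove blocks of $2t$ consecutive indices, each of which splits into pairs at distance $t$, until $I''<2t$ indices remain. If $I''>t$, also pair the first $I''-t$ of these with the last $I''-t$. What is left is a run of $I'\le t<I$ consecutive indices. Each pair has product at most $M_{I-1}$. By induction the whole product is at most
\[
M_{I-1}^{(I-I')/2}\prod_{i<I'}\sqrt{M_i}\le\prod_{i<I}\sqrt{M_i}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:line}]
Use linear programming to find a sequence $v'$ in $[-1,1]$, supported on $u\le10E/\lambda$, with $|\widehat\phi\,\widehat{v'}-\tilde V|=O(\rho)$ on the band. The truncation of $v$ is feasible. It suffices to constrain real and imaginary parts on a grid of mesh $e^{-6E}$ within each step, because $\widehat\phi\,\widehat{v'}$ is $O(\lambda^{-2})$-Lipschitz. We output $\widehat{v'}(s)$.

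The function $H=\frac\lambda4(\widehat v-\widehat{v'})$ is analytic and bounded by $1$ on $\Re w\ge\lambda$. The Poisson kernel of this half-plane at $s$ is at least $(1-3\gamma)\mathcal P$. Since $\log|H|\le0$, the Poisson inequality gives
\[
\log|H(s)|\le(1-3\gamma)\int_{-\Omega}^\Omega\log|H(\lambda+\ii\theta)|\,\mathcal P(\theta)\,d\theta\le O(1)-(1+2\gamma)E.
\]
As $4/\lambda\le4e^{\gamma E}$, the output is within $e^{-E}$ of $\widehat v(s)$.
\end{proof}

\section{Equivalence with the worst case: Proof of Theorem~\ref{thm:equiv}}

In this section $\delta$ is constant. Let $d(m)$ be the least total variation distance between the trace laws of two distinct $m$-bit strings. It is nonincreasing in $m$. Standard hypothesis testing gives $\Omega(1/d(m))\le W(m)\le O(m/d(m)^2)$. By \cite{OAIc} and Theorem~\ref{thm:main}, for large $m$,
\[
m\le1/d(m)\le\exp(\log^{2.5}m).
\]
In particular $\log W(m)=\Theta(\log(1/d(m)))$, so it suffices to bound $W(n,\sigma)$ in terms of $d$.

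\subsection{The lower bound}

We follow the embedding argument of \cite{MPV,HL}. Let $m=\lfloor L^{1/3}\rfloor$, and let the strings $u,u'$ attain $d(m)$. Form $\xw$ from $\lfloor n/m\rfloor$ independent uniform choices from $\{u,u'\}$, followed by zeros. After perturbation, a block is equally likely to be $u$ or $u'$. It is one of the two with probability at least $e^{-\sigma m}=n^{-o(1)}$. So with probability $1-o(1)$, some block lies in $\{u,u'\}$.

Exchanging $u$ and $u'$ in the first such block is a measure-preserving involution. It changes the trace law by at most $d(m)$. An algorithm with $T$ traces therefore succeeds with probability at most $\frac12+\frac12Td(m)+o(1)$. This must be at least $0.81$, so $T\ge1/(2d(m))$.

\subsection{The upper bound}

If $L=n$ there is nothing to prove. Otherwise take $h=O(L)$, $\ell$ and the random padding as in Lemma~\ref{lem:align}. Put $\rho=\ell^2$, $M=\lceil\rho^{1.1}\rceil$ and $k=\lceil2\log_2\rho\rceil$. Call a position $a$ an \emph{anchor} if the word of length $3k$ starting at $a$ starts at no other position within distance $\rho$ of $a$. The plan is to isolate the string between two anchors.

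\begin{claim}\label{clm:anchor}
With probability at least $1-\eta/100$, every interval of length $M$ in the extended string contains an anchor.
\end{claim}

\begin{proof}
Consider $2k+1$ consecutive blocks of length $\rho$. By averaging, some word $w^*\in\{0,1\}^k$ has at most $1/10$ expected occurrences starting in them. For a block $I$, let $j(I)\in[1:k]$ be least such that the prefix of $w^*$ of that length has at most $1/10$ expected occurrences starting in $I$. Start at the middle block and move to a neighbor with larger $j$ for as long as possible. After fewer than $k$ moves we reach a block $I$ whose two neighbors have no larger value.

Let $j=j(I)$ and let $w$ be the prefix of length $j$. It has at least $\sigma/20$ expected occurrences in $I$, and at most $3/10$ in $I$ and its neighbors together. Call an occurrence at $a\in I$ \emph{isolated} if these three blocks contain no occurrence at distance at least $j$ from $a$. Disjoint occurrences are independent, so the expected number of isolated occurrences is at least $0.7\sigma/20$. There are never more than $j$ of them. Hence one exists with probability at least $\sigma/(30k)$.

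An isolated occurrence is an anchor. Indeed, suppose $x[a:a+3k-1]$ recurs at distance $t\le\rho$. Then so does $w$, so $t<j$ and the word has period $t$. But then $w$ also occurs at a distance in $[j:2j-1]$, a contradiction.

An interval of length $M$ contains $h^3$ such groups of blocks that depend on disjoint sets of bits. All of them fail with probability at most $e^{-h^{3/2}}$. Take a union bound over intervals.
\end{proof}

Move the origin to the first unknown bit, and use {\tt Align} with $B=4M$.

\begin{claim}\label{clm:two}
Let $x$ have anchors $a\in[-3M:-2M]$ and $b\in[M:2M]$. Let $x'$ agree with $x$ at all negative positions, with $x'_0\ne x_0$. Let $S$ have any distribution on $[-4M-\ell:-4M]$. Then the laws of the first $20M$ bits of the traces of $x[S:\infty)$ and $x'[S:\infty)$ are at total variation distance at least $d(5M)^{O(1)}$.
\end{claim}

\begin{proof}
Let $w,w'$ be the two anchor words and let $\eps=d(5M)/\rho^3$. Errors of size $e^{-\sqrt\rho}$ are negligible compared with any fixed power of $\eps$, and we suppress them.

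Let $f(Y_0,Y_1)$ be bounded by $1$ and vanish unless $|Y_0|+|Y_1|\le10M$. Define $\Gamma_x(z)$ as follows. Sum over all embeddings of $ww'$ as a subsequence of $x[S:\infty)$. Weight each embedding by $z^j$, where $j$ counts the skipped positions inside the span of $w$ and inside the span of $w'$. Multiply by $f(Y_0,Y_1)$, where $Y_0$ is a trace of the part before $w$ and $Y_1$ is a trace of the part between the two words. Finally take the expectation. Then $|\Gamma_x(z)|\le O(M^2)(1-|z|)^{-6k}$.

As in \eqref{eq:gen}, the corresponding sum computed on a trace at the point $y$ has mean $p^{6k}\Gamma_x(\delta+py)$. Apply Lemma~\ref{lem:cont} with $\chi(z(\zeta))=1+\zeta$, $A_1=4$ and $\mathcal B=\rho^{O(1)}$. We get an estimator of $\Gamma_x(0)$ with bias $\eps$, bounded by $\eps^{-O(1)}$. Bits of the trace beyond the first $20M$ affect it negligibly. So if the claim fails, then
\begin{equation}\label{eq:close}
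|\Gamma_x(0)-\Gamma_{x'}(0)|=O(\eps)\qquad\text{for every such }f.
\end{equation}
At $z=0$ only contiguous occurrences of $w$ and $w'$ count.

Let $D=b-a-3k$ and let $\mathcal W$ be the event $\big||Y_1|/p-D\big|\le\rho/2$. Take $f$ to be the product of $\mathbf 1_{\mathcal W}$, a function $f_1(Y_1)$ bounded by $1$ on $\mathcal W$, and the indicator of $\big||Y_0|/p-a-4M\big|\le\rho/2$. By concentration of trace lengths and the anchor property,
\[
\Gamma_x(0)=\E f_1\big(\Del(x[a+3k:b-1])\big),\qquad
\Gamma_{x'}(0)=\sum_{b'}\E\big[\mathbf 1_{\mathcal W}f_1\big(\Del(x'[a+3k:b'-1])\big)\big].
\]
Here $b'$ ranges over the occurrences of $w'$ in $x'$ within distance $\rho$ of $b$.

First choose $f_1=\rho^{-2}\big((|Y_1|/p-D)^2-\delta|Y_1|/p^2\big)$. Its mean at $b'$ is $\rho^{-2}(b'-b)^2$, so $\Gamma_x(0)=0$, and the term $b'=b$ of $\Gamma_{x'}(0)$ vanishes. Every other term is at least $\rho^{-2}\Pr_{b'}[\mathcal W]$. For $|b'-b|\le\rho/4$ this holds because $\mathcal W$ fails with negligible probability. For larger $|b'-b|$ it holds because $f_1\ge1/100$ except with negligible probability. So \eqref{eq:close} gives $\sum_{b'\ne b}\Pr_{b'}[\mathcal W]=O(\rho^2\eps)$.

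Next, $f_1=1$ shows that $w'$ occurs at $b$ in $x'$. Finally, general $f_1$ shows that the distinct strings $x[a+3k:b-1]$ and $x'[a+3k:b-1]$ have trace laws within $O(\rho^2\eps)<d(5M)$ of each other. Their length is at most $5M$, so this is a contradiction.
\end{proof}

Up to negligible error, the law of the first $20M$ bits after the stopping point is determined by the known prefix and the next $O(M)$ bits. There are thus $2^{O(M)}$ candidate laws. By Claim~\ref{clm:two}, every candidate with the wrong next bit is at distance at least $d(5M)^{O(1)}$ from the truth. This is far larger than the alignment error $e^{-h^2}$. The minimum distance estimator \cite[Chapter 6]{DL} therefore finds the next bit, with failure probability $1/(100n)$, from $(M+\log n)\,d(5M)^{-O(1)}$ traces. We reuse these traces for all $n$ bits, and handle the random padding by Markov's inequality as before. Since $5M\le L^{O(1)}$, Theorem~\ref{thm:equiv} follows.\qed

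\begin{thebibliography}{BBM$^+$18}
\bibitem[BBM$^+$18]{BBMZS} T.~Bendory, N.~Boumal, C.~Ma, Z.~Zhao and A.~Singer. Bispectrum inversion with application to multireference alignment. \emph{IEEE Trans. Signal Process.}, 2018.
\bibitem[BKKM04]{BKKM} T.~Batu, S.~Kannan, S.~Khanna and A.~McGregor. Reconstructing strings from random traces. \emph{SODA}, 2004.
\bibitem[BVW26]{BVW} A.~Burudgunte, P.~Valiant and H.~Wang. Quasipolynomial trace reconstruction. arXiv:2607.04073, 2026.
\bibitem[CDL$^+$21]{CDLSS} X.~Chen, A.~De, C.~H.~Lee, R.~A.~Servedio and S.~Sinha. Polynomial-time trace reconstruction in the smoothed complexity model. \emph{SODA}, 2021. arXiv:2008.12386.
\bibitem[Cha21]{Chase} Z.~Chase. Separating words and trace reconstruction. \emph{STOC}, 2021.
\bibitem[dB05]{dB} C.~de Boor. Divided differences. \emph{Surveys in Approximation Theory}, 1, 2005.
\bibitem[DL01]{DL} L.~Devroye and G.~Lugosi. \emph{Combinatorial Methods in Density Estimation}. Springer, 2001.
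\bibitem[DOS17]{DOS} A.~De, R.~O'Donnell and R.~A.~Servedio. Optimal mean-based algorithms for trace reconstruction. \emph{STOC}, 2017.
\bibitem[HL20]{HL} N.~Holden and R.~Lyons. Lower bounds for trace reconstruction. \emph{Ann. Appl. Probab.}, 2020.
\bibitem[HMPW08]{HMPW} T.~Holenstein, M.~Mitzenmacher, R.~Panigrahy and U.~Wieder. Trace reconstruction with constant deletion probability and related results. \emph{SODA}, 2008.
\bibitem[HPPZ20]{HPPZ} N.~Holden, R.~Pemantle, Y.~Peres and A.~Zhai. Subpolynomial trace reconstruction for random strings and arbitrary deletion probability. \emph{Math. Stat. Learn.}, 2. arXiv:1801.04783.
\bibitem[MPV14]{MPV} A.~McGregor, E.~Price and S.~Vorotnikova. Trace reconstruction revisited. \emph{ESA}, 2014.
\bibitem[NP17]{NP} F.~Nazarov and Y.~Peres. Trace reconstruction with $\exp(O(n^{1/3}))$ samples. \emph{STOC}, 2017.
\bibitem[Ope26a]{OAIa} OpenAI. A latest-anchor induction with spectrally compact masks for worst-case trace reconstruction. Preprint, \texttt{github.com/openai/math}, October 2026.
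\bibitem[Ope26b]{OAIb} OpenAI. Uniform quasipolynomial-time trace reconstruction. Preprint, \texttt{github.com/openai/math}, October 2026.
\bibitem[Ope26c]{OAIc} OpenAI. Quantitative lower bounds for trace reconstruction. Preprint, \texttt{github.com/openai/math}, September 2026.
\bibitem[PZ17]{PZ} Y.~Peres and A.~Zhai. Average-case reconstruction for the deletion channel: Subpolynomially many traces suffice. \emph{FOCS}, 2017.
\bibitem[Rub23]{Rub} I.~Rubinstein. Average-case to (shifted) worst-case reduction for the trace reconstruction problem. \emph{ICALP}, 2023. arXiv:2207.11489.
\end{thebibliography}

\end{document}
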